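\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hu}{\widehat{\mathfrak{u}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
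\newcommand{\e}{\mathrm{e}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Whit}{\operatorname{Whit}}
\newcommand{\Zhu}{\operatorname{Zhu}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}

\title[Irreducible characters for affine $\W$-algebras]{Skryabin equivalence and irreducible characters for affine $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\W^k(\g,f)$ be the affine $\W$-algebra associated with a simple Lie algebra $\g$, a nilpotent element $f$ and a level $k$. For all $f$ and $k$, we prove that its positive energy modules, untwisted or twisted, form a category equivalent to a category of generalized Whittaker modules over an affine Lie algebra. We deduce a closed formula for the character of every simple module with a finite-dimensional top space. Its inputs are the dimension and the primitive ideal of the top space and, at non-critical levels, affine Kazhdan--Lusztig polynomials. As applications, we obtain the characters of all simple $\W$-algebras of non-critical level, and the Kazhdan--Lusztig multiplicity formula for Verma and Wakimoto modules when $f$ is principal in a Levi subalgebra.
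\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra over $\C$, $(e,2x,f)$ an $\mathfrak{sl}_2$-triple in $\g$ and
\[
\g=\bigoplus_{j\in\frac12\Z}\g_j
\]
the eigenspace decomposition of $\ad x$. For $k\in\C$, the Drinfeld--Sokolov reduction produces the $\W$-algebra $\W=\W^k(\g,f)$ \cite{KRW}. Genra \cite{G} constructed Wakimoto representations and parabolic inductions for these vertex algebras. In type $A$ they chiralize the coproducts which Brundan and Kleshchev \cite{BK} used to study simple modules over finite $\W$-algebras and their characters.

The problem of finding the characters of the simple $\W$-modules goes back to \cite{FKW, DV, KRW}. Arakawa solved it for minimal $f$ \cite{A1}, for principal $f$ \cite{A2}, and for ordinary Ramond twisted modules in type $A$ \cite{A3}. Further cases at admissible levels are treated in \cite{AE}. In this paper, we give a character formula for every nilpotent element, in the untwisted and in the twisted sectors.

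To state our results, fix an automorphism $\sigma$ of $\g$ of finite order $r$ that fixes $e,x,f$. It defines a sector of twisted $\W$-modules. The choice $\sigma=1$ gives the Ramond sector, and $\sigma=\e^{2\pi i\ad x}$ gives the untwisted modules. Fix also a semisimple element $\vartheta\in\g^\sigma$ that commutes with $e,x,f$ and whose eigenvalues on $\g$ are rational numbers of absolute value less than $1/r$. Set
\[
\m=\{u\in\g^\sigma\mid[\vartheta,u]=0\},
\]
and let $\z$ be the center of this reductive Lie algebra.

We denote by $\Oc(\W)$ the category of modules in the sector $\sigma$ that are non-negatively graded by the energy corrected by $\vartheta$; see Section \ref{modules sec}. For $\vartheta=0$ these are the positive energy modules, and for generic $\vartheta$ we get an analogue of the category $\Oc$. Up to shifts, the simple objects are the modules $\LL(E)$, where the top space $E$ is a simple module over the finite $\W$-algebra $U(\m,f)$. Each $\LL(E)$ is the simple quotient of a Verma module $\MM(E)$.

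The same data grade the $\sigma$-twisted affine Lie algebra $\hg$, and the part of degree zero of its loop algebra is $\m$. Let $\Whit(\hg)$ be the category of non-negatively graded $\hg$-modules of level $k$ that are generalized Whittaker modules for $(\m,f)$.

\begin{thmA}[Theorem \ref{equiv thm}]
For all $f,\sigma,\vartheta$ and all $k\in\C$, the Drinfeld--Sokolov reduction is concentrated in one cohomological degree on $\Whit(\hg)$ and defines an equivalence of abelian categories
\[
H\colon\Whit(\hg)\xrightarrow{\ \sim\ }\Oc(\W).
\]
\end{thmA}

For principal $f$ and $\sigma=1$, such an equivalence is due to Raskin and Dhillon--Raskin \cite{R,DR}. For finite $\W$-algebras it is due to Skryabin \cite{Sk} and Losev \cite{L2}.

Now let $E$ be a finite-dimensional simple $U(\m,f)$-module. It determines a primitive ideal $I_E$ of $U(\m)$, and $I_E$ is the annihilator of a simple highest weight $\m$-module $\bar L(\mu)$ by \cite{Du}. Expand the character of the simple $\hg$-module of level $k$ with top space $\bar L(\mu)$ in Verma characters:
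\begin{equation}\label{c eq}
\ch L(\mu)=\sum_\nu c_{\mu,\nu}\ch M(\nu).
\end{equation}
Let $p(\nu)\geq0$ be the degree in which the weight $\nu$ lies, $\xi$ the half sum of the positive coroots of $\m$, and $\hu_-^f$ the centralizer of $f$ in the negative part of $\hg$.

\begin{thmB}[Theorem \ref{char thm}]
Set $m=\frac12(\dim\m^f-\operatorname{rank}\m)$. For all $k\in\C$,
\begin{equation}\label{main eq}
\ch\LL(E)=\dim E\cdot\ch S(\hu_-^f)\cdot
\frac{\sum_\nu c_{\mu,\nu}\,\nu(\xi)^m\,\e^{(\nu-\mu)|_\z}\,q^{p(\nu)}}
{\sum_{p(\nu)=0}c_{\mu,\nu}\,\nu(\xi)^m}.
\end{equation}
\end{thmB}

For $k\neq-h^\vee$, the integers $c_{\mu,\nu}$ are given by Kazhdan--Lusztig polynomials \cite{KT}. Every simple ordinary module is of the form $\LL(E)$ (Remark \ref{ordinary rem}). The leading coefficient $\dim E$ is an input of the formula. Its computation is a problem on finite $\W$-algebras, solved in \cite{L3} for integral central characters. At the critical level \eqref{main eq} remains valid, but we do not evaluate the $c_{\mu,\nu}$.

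Suppose that $f$ is principal in $\m$. In the untwisted and Ramond sectors, this can be arranged whenever $f$ is principal in a Levi subalgebra, hence always in type $A$. Then $U(\m,f)$ is the center of $U(\m)$, so a weight $\lambda$ of $\hg$ defines modules $\MM(\lambda)$ and $\LL(\lambda)$.

\begin{thmC}[Theorem \ref{KL thm}]
Suppose that $f$ is principal in $\m$. For all $k\in\C$, all $\lambda$ and all $\m$-antidominant $\mu$,
\[
[\MM(\lambda):\LL(\mu)]=[M(\lambda):L(\mu)].
\]
\end{thmC}

A formula of this kind was predicted by de Vos and van Driel \cite{DV}, who assumed the necessary properties of the reduction functor. It also gives the composition factors of the Wakimoto representations of \cite{G} (Corollary \ref{Wak cor}).

Let $\W_k(\g,f)$ be the simple graded quotient of $\W$. The reduction of the simple affine vertex algebra often vanishes, and then says nothing about $\W_k(\g,f)$. The following result has no such restriction.

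\begin{thmD}[Theorem \ref{vacuum thm}]
For all $f$ and $k$, the module $\W_k(\g,f)$ is the reduction of a simple highest weight module $L(\mu)$, with $\mu$ specified in Section \ref{vacuum sec}. Its character is given by \eqref{main eq} with this $\mu$ and $\dim E=1$.
\end{thmD}

The proofs have two ingredients. The first is that the reduction commutes with induction and with coinduction from an \emph{arbitrary} $\m$-module (Theorem \ref{ind thm}). The plan of comparing Verma modules and their duals is Arakawa's. He carried it out on a parabolic category $\Oc$ in the Ramond sector, for $f$ admitting a good even grading \cite{A2,A3}. We refine the decomposition of the complex in \cite{KW1} to a system of generators on which the differential is linear. The comparison then becomes a PBW statement, with no condition on the grading or the module.

The second ingredient is needed because not every $E$ comes from that parabolic category (see Section \ref{subregular sec}). Theorem A replaces $\LL(E)$ by a simple Whittaker module over $\hg$, which has no character in the usual sense. However, its graded pieces and those of $L(\mu)$ are images of the same Shapovalov matrices with entries in $U(\m)$. We show that the normalized rank of an invariant matrix on a simple module depends only on the annihilator of the module (Proposition \ref{rank prop}). This is in the spirit of the work of Joseph \cite{J2} and Losev \cite{L3} on Goldie ranks, and it uses asymptotic ranks as in \cite{El}.

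The paper is organized as follows. In Section \ref{W sec}, we recall $\W$-algebras and fix the categories and functors. In Section \ref{red sec}, we compute reductions of induced and coinduced modules and deduce exactness. In Section \ref{equiv sec}, we prove Theorem A. In Section \ref{rank sec}, we study ranks of invariant matrices. In Section \ref{char sec}, we prove Theorems B, C and D. In Section \ref{ex sec}, we give examples.

\section{Affine $\W$-algebras}\label{W sec}

\subsection{Definitions of $\W$-algebras}
We follow \cite{KRW,KW1}, with the conventions of \cite{G}. Let $(\cdot|\cdot)$ be the normalized invariant form of $\g$, and set $\chi=(f|\cdot)$. Choose a basis $\{e_\alpha\}$ of $\g_{>0}$ consisting of common eigenvectors of $x,\sigma,\z$. For $u\in\g$, let $c_{u,\beta}^\alpha$ be the coefficient of $e_\alpha$ in the $\g_{>0}$-component of $[u,e_\beta]$. Set
\[
C=V^k(\g)\otimes F_{\mathrm{ch}}(\g_{>0})\otimes\Phi(\g_{\frac12}).
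\]
The second factor has odd generators $\varphi_\alpha,\varphi^\alpha$ with $\varphi_\alpha(z)\varphi^\beta(w)\sim\delta_{\alpha,\beta}/(z-w)$. The third has even generators $\Phi_u$, $u\in\g_{\frac12}$, with $\Phi_u(z)\Phi_v(w)\sim\chi([u,v])/(z-w)$. We call these generators ghosts. We set $\Phi_u=0$ for $u\in\g_{\geq1}$, and extend $\varphi_{e_\alpha}=\varphi_\alpha$ linearly. The differential $d$ is the zero mode of
\begin{equation}\label{d eq}
\sum_\alpha\bigl(e_\alpha+\Phi_{e_\alpha}+\chi(e_\alpha)\bigr)\varphi^\alpha
-\frac12\sum_{\alpha,\beta,\gamma}c_{e_\alpha,\beta}^\gamma\,\varphi_\gamma\varphi^\alpha\varphi^\beta,
\end{equation}
and $\W=H(C,d)$. The conformal weights are $\Delta(u)=1-j$ for $u\in\g_j$, $\Delta(\varphi_\alpha)=1-\Delta(\varphi^\alpha)=\Delta(e_\alpha)$ and $\Delta(\Phi_u)=\frac12$. The operators $\Delta,\sigma,\z$ act on $C$ and commute with $d$. A vector is called \emph{homogeneous} if it has a parity and is an eigenvector for all of them.

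\subsection{Generators of the complex}\label{gen sec}
For $u\in\g$, set $J^u=u+\sum c_{u,\beta}^\alpha:\!\varphi_\alpha\varphi^\beta\!:$. Let $R^-$ be the span of all $\varphi_\alpha$ and $d\varphi_\alpha$. Let $R^+$ be the span of all $J^u$ with $u\in\g_{\leq0}$, all $\Phi_u$ and all $\varphi^\alpha$. The following facts are proved in \cite[Sections 2 and 4]{KW1}.
\begin{enumerate}
\item[(W1)] $d\varphi_\alpha=J^{e_\alpha}+\Phi_{e_\alpha}+\chi(e_\alpha)|0\rangle$.
\item[(W2)] $R^+$ has positive conformal weights and freely generates a $d$-stable vertex subalgebra $C_+$. Modulo products and derivatives, $d$ sends the generators $J^u$ and $\Phi_u$ to $\pm\sum_\alpha\chi([u,e_\alpha])\varphi^\alpha$.
\item[(W3)] $\W$ is the kernel of $d$ on the subalgebra $C_+^0$ strongly generated by these $J^u$ and $\Phi_u$. It is freely generated by vectors $W^u$, $u\in\g^f$, with $W^u\equiv J^u$ modulo products and derivatives.
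\end{enumerate}
We choose $u\mapsto W^u$ linear and compatible with $\Delta,\sigma,\z$, and denote its image by $R^\W$.

The map $\g_{\leq0}\oplus\g_{\frac12}\to\g_{>0}^*$ in (W2) is surjective with kernel $\g^f$. Let $X$ be a complement to $\{J^u\mid u\in\g^f\}$ in the even part of $R^+$, spanned by homogeneous vectors. Set
\[
\widetilde R^+=R^\W\oplus X\oplus dX.
\]
This space projects isomorphically onto $R^+$ modulo products and derivatives. By induction on the conformal weight, it strongly generates $C_+$. Moreover,
\begin{equation}\label{R eq}
R:=R^-\oplus\widetilde R^+\ \text{ is a subcomplex of }C,\qquad H(R,d)=R^\W.
\end{equation}

\subsection{Graded twisted modules}\label{modules sec}
Let $V$ be a vertex subalgebra of $C$ spanned by homogeneous vectors. A module \emph{in the sector $\sigma$} is a $\sigma\e^{2\pi i\Delta}$-twisted $V$-module; see \cite{Li,KW2}. Thus $a(z)=\sum_n a_nz^{-n-\Delta(a)}$ for homogeneous $a$, where $n$ runs over the numbers such that $\sigma a=\e^{2\pi in}a$.

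If $\vartheta$ acts on $a$ by $\vartheta(a)$, we call $p=n+\vartheta(a)$ the \emph{degree} of $a_n$ and write $a_{[p]}=a_n$. The degrees lie in a cyclic group $\Lambda\subset\mathbb{Q}$. Let $\Oc(V)$ be the category of modules in the sector $\sigma$ equipped with a grading
\[
M=\bigoplus_{p\in\Lambda,\ p\geq0}M_p,\qquad a_{[p']}M_p\subset M_{p-p'}.
\]
Morphisms preserve the grading. We write $M\langle p\rangle$ for $M$ with all degrees raised by $p\geq0$.

Let $\U=\bigoplus_p\U_p$ be the degreewise completed algebra of modes of $V$ in this sector, defined as in \cite{FZ}. Set
\[
P(V)=\U/\overline{\U\,\U_{>0}},\qquad P'(V)=\U/\overline{\U_{<0}\,\U}.
\]
Their common part of degree zero is an algebra $\Zhu(V)$, which acts on $M_0$ for all $M\in\Oc(V)$. The functor $M\mapsto M_0$ has the left and right adjoints
\[
M_V(T)=P(V)\otimes_{\Zhu(V)}T,\qquad
M_V^\vee(T)=\bigoplus_p\Hom_{\Zhu(V)}(P'(V)_p,T).
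\]
Both have top space $T$. Let $L_V(T)$ be the image of the canonical map $M_V(T)\to M_V^\vee(T)$. The simple objects of $\Oc(V)$ are the shifts of the $L_V(T)$ with $T$ simple. For $V=\W$ we write $\MM,\MM^\vee,\LL$, and for $V=V^k(\g)$ we write $M,M^\vee,L$.

\begin{rem}\label{ordinary rem}
Let $k\neq-h^\vee$. A simple ordinary $\W$-module in the sector $\sigma$ is of the form $\LL(E)$ with $\dim E<\infty$, for every choice of $\vartheta$. Indeed, $\vartheta$ acts on $\W$ as the zero mode of a field of weight one, so it grades the module. By Lemma \ref{PBW lem} below for $\vartheta=0$, the module is obtained from its lowest $L_0$-eigenspace by applying modes $W^u_n$ with $n\leq-1/r$. These modes have negative degree for every $\vartheta$.
\end{rem}

Let $\hg$ be spanned by the $ut^n$ with $\sigma u=\e^{2\pi in}u$, a central element $K$, and a derivation $D$ acting on $ut^n$ by the degree $n+\vartheta(u)$. The bracket is $[ut^n,vt^{n'}]=[u,v]t^{n+n'}+n\delta_{n,-n'}(u|v)K$. This is an affine Kac--Moody algebra \cite[Chapter 8]{Ka}. The sign of the degree gives a parabolic decomposition
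\[
\hg=\hu_-\oplus(\m\oplus\C K\oplus\C D)\oplus\hu_+.
\]
The substitution
\begin{equation}\label{shift eq}
u_n=ut^n+k(x|u)\delta_{n,0}
\end{equation}
identifies $\Oc(V^k(\g))$ with the category of non-negatively graded $\hg$-modules of level $k$, where $D$ acts on $M_p$ by $-p$. For an $\m$-module $N$, we have isomorphisms of $\m$-modules
\begin{equation}\label{pieces eq}
M(N)_p\simeq U(\hu_-)_{-p}\otimes N,\qquad M^\vee(N)_p\simeq U(\hu_+)_p^*\otimes N.
\end{equation}

\subsection{Finite $\W$-algebras}\label{finite sec}
The algebra of modes of $C$ is a completed enveloping algebra of the Lie superalgebra spanned by the modes of $\g$, the modes of the ghosts and $1$; see \cite{Li}. Hence
\[
\bar C:=\Zhu(C)=U(\m)\otimes\mathrm{Cl}(\m_{>0}\oplus\m_{>0}^*)\otimes\bar\Phi,
\]
where $\bar\Phi$ is the Weyl algebra of $\m_{\frac12}$. The factors in each term of \eqref{d eq} supercommute. The image $\bar d\in\bar C$ of $d$ is therefore given by \eqref{d eq} with the sums restricted to $\m_{>0}$.

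Let $Q_0$ be the $\m$-module induced from the character $-\chi$ of $\m_{\geq1}$. The finite $\W$-algebra is $U(\m,f)=Q_0^{\ad\m_{>0}}$, and $H^i(\m_{>0},Q_0)=0$ for $i>0$ \cite{GG}. We have
\begin{equation}\label{finite eq}
H(\bar C,\ad\bar d)\simeq U(\m,f),
\end{equation}
see the appendix of \cite{DK}. We need the following description of this isomorphism. Let $\bar C'$ be the differential subalgebra generated by $\m$, the $\varphi^\alpha$, and the $\varphi_u$ with $u\in\m_{\geq1}$. The complex $\bar C$ is obtained from $\bar C'$ by freely adjoining the pairs $\varphi_u$ and $[\bar d,\varphi_u]\in\Phi_u+\bar C'$ for $u\in\m_{\frac12}$. So the inclusion is a quasi-isomorphism. In turn, $\bar C'$ is the Koszul resolution of the Chevalley--Eilenberg complex of $\m_{>0}$ with coefficients in $Q_0$. Thus each element of $U(\m,f)$ is represented by a cocycle
\begin{equation}\label{cocycle eq}
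c\in y+\sum_{u\in\m_{\geq1}}\bar C'\varphi_u,
\end{equation}
where $y\in U(\m)$ is a lift of that element.

\subsection{Reduction functors}
Fix a Lagrangian subspace $\ell\subset\m_{\frac12}$ and set $\n=\ell\oplus\m_{\geq1}$. Let
\[
\bar\F=\textstyle\bigwedge(\m_{>0}^*)\otimes\bar\Phi/\bar\Phi\Phi_\ell,
\]
and let $\F$ be the Fock module of the ghosts induced from $\bar\F$. For $M\in\Oc(V^k(\g))$ and an $\m$-module $N$, set
\[
H^i(M)=H^i(M\otimes\F,d)\in\Oc(\W),\qquad \bar H^i(N)=H^i(N\otimes\bar\F,\bar d).
\]
Then $H^i(M)_0=\bar H^i(M_0)$. The space $\bar H^i(N)$ is the cohomology of $\m_{>0}$ acting on $N\otimes\bar\Phi/\bar\Phi\Phi_\ell$ by $u+\Phi_u+\chi(u)$.

The positive and negative modes of the ghosts are perfectly paired, so $\F$ is also coinduced from $\bar\F$. Hence
\begin{equation}\label{tensor eq}
M(N)\otimes\F=M_C(N\otimes\bar\F),\qquad M^\vee(N)\otimes\F=M^\vee_C(N\otimes\bar\F).
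\end{equation}

\section{Reductions of induced and coinduced modules}\label{red sec}

\subsection{PBW bases}
Let $V$ be as in Section \ref{modules sec}. Suppose that $V$ has a $\frac12\Z_{\geq0}$-grading $\wt$ which commutes with $\Delta,\sigma,\z$, satisfies $\wt(a_{(n)}b)=\wt a+\wt b-n-1$, and has $\C|0\rangle$ as its part of weight zero. The weight of an arbitrary vector is that of its leading component.

A \emph{generating space} is a subspace $Y\subset V$ with a finite homogeneous basis whose leading components have positive weights and strongly generate $V$. Let $Y_p$ be the superspace with basis the symbols $a_{[p]}$, where $a$ runs over those basis vectors that have a mode of degree $p$. The supersymmetric algebras $S(Y_{\leq0})$ and $S(Y_{\geq0})$ are graded by degree and by weight. An \emph{ordering} assigns to each monomial an average of products of its factors in some orders, with the usual signs. It defines maps
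\begin{equation}\label{order eq}
S(Y_{\leq0})\to P(V),\qquad S(Y_{\geq0})\to P'(V).
\end{equation}

\begin{lemma}\label{PBW lem}
The maps \eqref{order eq} are surjective. Suppose that they are bijective for one ordering. Then they are bijective for every ordering, and for every generating space whose basis has the same parities, weights and eigenvalues of $\sigma,\vartheta$ as that of $Y$.
\end{lemma}
\begin{proof}
Let $G_w\subset P(V)$ be spanned by the products of modes of vectors of $V$ of total weight at most $w$. The Borcherds identity gives
\begin{align*}
[a_{(n)},b_{(n')}]&=\sum_{j\geq0}\binom nj(a_{(j)}b)_{(n+n'-j)},\\
\sum_{j\geq0}\binom nj(a_{(j-1)}b)_{(n+n'-j)}&=\sum_{j\geq0}\bigl(a_{(n-1-j)}b_{(n'+j)}\pm b_{(n'-1-j)}a_{(n+j)}\bigr),
\end{align*}
and these sums are finite on each vector. By the first formula, the modes supercommute on the associated graded space. Hence the modes of positive degree act there by zero. By the second, the modes of $a_{(-1)}b$ act there as sums of products of modes of $a$ and $b$. The modes of $\partial a$ are multiples of those of $a$. Therefore the associated graded space is a quotient of $S(Y_{\leq0})$.

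By induction on $w$, the part of $S(Y_{\leq0})$ of weight at most $w$ maps onto $G_w$, for any ordering. This part is finite-dimensional in each degree, so the last assertion follows by comparing dimensions. The proof for $P'(V)$ is the same.
\end{proof}

\begin{prop}\label{PBW prop}
Order each monomial in the modes of $R$ by symmetrizing its factors from $R^-$ and from $\widetilde R^+$ separately. Place the former on the left in the first two maps below, and on the right in the third. Then
\[
S(R_0)\to\bar C,\qquad S(R_{<0})\otimes\bar C\to P(C),\qquad \bar C\otimes S(R_{>0})\to P'(C)
\]
are bijective. These orderings intertwine the differential induced by \eqref{R eq} with $\ad d$.
\end{prop}
\begin{proof}
Grade $C$ by giving weight $1$ to $\g$ and weight $\frac12$ to every ghost. For the span of $\g$ and the ghosts, the maps \eqref{order eq} are bijective by the usual PBW theorem. By (W1) and Lemma \ref{PBW lem}, they are bijective for $R^-\oplus R^+$.

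Next take $V=C_+$ and $\wt=\Delta$. The surjection $S(R^+_{\leq0})\to P(C_+)$ is injective, because its composition with $P(C_+)\to P(C)$ is injective. It follows that multiplication gives isomorphisms
\[
S(R^-_0)\otimes\Zhu(C_+)\simeq\bar C,\qquad
S(R^-_{<0})\otimes P(C_+)\otimes_{\Zhu(C_+)}\bar C\simeq P(C).
\]
By Lemma \ref{PBW lem}, we may replace $R^+$ by $\widetilde R^+$ in $C_+$. Thus $\Zhu(C_+)\simeq S(\widetilde R_0^+)$ and $P(C_+)\simeq S(\widetilde R^+_{<0})\otimes\Zhu(C_+)$. This gives the first two bijections, and the third is symmetric.

Finally, $[d,a_{[p]}]=(da)_{[p]}$, and $d$ preserves $R^-$ and $\widetilde R^+$. Symmetrization commutes with any derivation that preserves the span of the factors. This completes the proof.
\end{proof}

\subsection{Reductions}
We identify $R^\W_{<0}$ with $\hu_-^f$.

\begin{theorem}\label{ind thm}
The natural map $\Zhu(\W)\to H(\bar C)=U(\m,f)$ is an isomorphism. For every $\m$-module $N$ and every $i$, the canonical maps
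\[
\MM(\bar H^i(N))\to H^i(M(N)),\qquad H^i(M^\vee(N))\to\MM^\vee(\bar H^i(N))
\]
are isomorphisms, and $\MM(\bar H^i(N))\simeq S(\hu_-^f)\otimes\bar H^i(N)$ as graded spaces.
\end{theorem}
\begin{proof}
In characteristic zero, the functor $S$ commutes with cohomology. By \eqref{R eq} and Proposition \ref{PBW prop}, the composition $S(R^\W_0)\to\Zhu(\W)\to H(\bar C)$ is bijective. Its first map is surjective by Lemma \ref{PBW lem}, so both maps are bijective.

Set $T=N\otimes\bar\F$ and $E=\bar H^i(N)$. By \eqref{tensor eq} and Proposition \ref{PBW prop}, the action of the modes gives isomorphisms of complexes
\[
S(R_{<0})\otimes T\xrightarrow{\sim}M(N)\otimes\F,\qquad
M^\vee(N)\otimes\F\xrightarrow{\sim}\Hom(S(R_{>0}),T),
\]
where $\Hom$ is taken degree by degree. By the K\"unneth formula, the compositions
\begin{gather*}
S(R^\W_{<0})\otimes E\to\MM(E)\to H^i(M(N)),\\
H^i(M^\vee(N))\to\MM^\vee(E)\to\Hom(S(R^\W_{>0}),E)
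\end{gather*}
are bijective. By Lemma \ref{PBW lem} for $\W$, the first map of the first line is surjective and the last map of the second line is injective. Hence all four maps are bijective.
\end{proof}

For $\vartheta=0$, the first assertion is the known description of the twisted Zhu algebra \cite{A2,DK,G2}.

\subsection{Exactness}\label{exact sec}
Let $\Nc$ be a full subcategory of $\m$-modules that is closed under subquotients and under tensoring with finite-dimensional semisimple modules. We call $\Nc$ \emph{acyclic} if there is an integer $i_0$ such that $\bar H^i$ vanishes on $\Nc$ for all $i\neq i_0$. We then write $\bar H=\bar H^{i_0}$ and $H=H^{i_0}$. Let $\widehat\Nc$ be the category of $M\in\Oc(V^k(\g))$ such that $M_p\in\Nc$ for all $p$. By \eqref{pieces eq}, it contains $M(N)$ and $M^\vee(N)$ for $N\in\Nc$.

\begin{theorem}\label{exact thm}
Let $\Nc$ be acyclic. Then $H^i$ vanishes on $\widehat\Nc$ for $i\neq i_0$. The functor $H$ is exact on $\widehat\Nc$, and $H(L(N))\simeq\LL(\bar H(N))$ for all $N\in\Nc$.
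\end{theorem}
\begin{proof}
We show by induction on $p$ that $H^i(M)_p=0$ for all $M\in\widehat\Nc$ and $i\neq i_0$. The case $p=0$ is the assumption. Consider the maps
\[
M(M_0)\to M,\qquad M\to M^\vee(M_0).
\]
Their kernels and cokernels vanish in degree zero, so they are positive shifts of objects of $\widehat\Nc$. By induction, the part of degree $p$ of their cohomology is concentrated in cohomological degree $i_0$. The same holds for $M(M_0)$ and $M^\vee(M_0)$ by Theorem \ref{ind thm}. The long exact sequences for the first map give $H^i(M)_p=0$ for $i>i_0$. Those for the second give $H^i(M)_p=0$ for $i<i_0$.

Hence $H$ is exact. It sends the image of $M(N)\to M^\vee(N)$ to the image of $\MM(\bar H(N))\to\MM^\vee(\bar H(N))$.
\end{proof}

The functor $H$ also respects gradings by $\z^*$, where $\bar\F$ has weight zero. For a space graded by $\Lambda\times\z^*$, set $\ch M=\sum\dim M_{p,\zeta}\,\e^\zeta q^p$. In $\ch\LL(E)$, we always give $E$ the weight zero.

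\begin{cor}\label{Euler cor}
Let $\Nc$ be acyclic. Let $M\in\widehat\Nc$ be $\z^*$-graded, with $\dim\bar H(M_p)<\infty$ for all $p$. Then
\[
\ch H(M)=\frac{\ch S(\hu_-^f)}{\ch S(\hu_-)}\sum_{p,\zeta}\dim\bar H(M_{p,\zeta})\,\e^\zeta q^p.
\]
\end{cor}
\begin{proof}
A finite-dimensional $\m$-module $V$ has an $\m_{>0}$-stable filtration with trivial factors. Hence $\dim\bar H(V\otimes N)=\dim V\dim\bar H(N)$ for $N\in\Nc$. By Theorem \ref{ind thm}, the formula holds for $M(M_0)$.

The difference of the two sides is additive in $M$. Its value on $M$ is thus its value on the cokernel of $M(M_0)\to M$ minus its value on the kernel. These are positive shifts of modules satisfying the hypotheses. By induction on $p$, the coefficient of $q^p$ in the difference vanishes.
\end{proof}

\section{Skryabin equivalence}\label{equiv sec}

\subsection{Whittaker modules}
Let $\Whit(\m)$ be the category of $\m$-modules on which $u+\chi(u)$ is locally nilpotent for all $u\in\n$. Let $\Wh(N)$ be the common kernel of these operators, and set $Q=U(\m)\otimes_{U(\n)}\C_{-\chi}$. By \cite{Sk} and \cite[Section 6]{GG}, the functor $\Wh=\Hom_\m(Q,\cdot)$ is an equivalence from $\Whit(\m)$ to the category of $U(\m,f)$-modules, and
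\begin{equation}\label{vanish eq}
H^i(\n,N\otimes\C_\chi)=0\qquad(i>0,\ N\in\Whit(\m)).
\end{equation}

\begin{lemma}\label{Wh lem}
$\Whit(\m)$ is acyclic with $i_0=\dim\ell$, and $\bar H\simeq\Wh$ as functors to $U(\m,f)$-modules.
\end{lemma}
\begin{proof}
The closure properties are clear. The $\m_{>0}$-module $\bar\Phi/\bar\Phi\Phi_\ell$ is induced from the character $\chi$ of $\n$. Shapiro's lemma and Poincar\'e duality give $\bar H^{i+\dim\ell}(N)\simeq H^i(\n,N\otimes\C_\chi)$. For $i=0$, this sends $v\in\Wh(N)$ to the class of $v\otimes\omega\otimes1$, where $\omega$ spans $\bigwedge^{\dim\ell}(\m_{>0}/\n)^*$. This vector is killed by $\varphi_u$ for $u\in\m_{\geq1}$. So the cocycle \eqref{cocycle eq} sends it to $yv\otimes\omega\otimes1$.
\end{proof}

Let $\Whit(\hg)$ be the category $\widehat\Nc$ for $\Nc=\Whit(\m)$. By Lemma \ref{Wh lem} and Theorem \ref{ind thm}, every $\MM(E)$ and every $\MM^\vee(E)$ is the reduction of an object of $\Whit(\hg)$.

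\subsection{Proof of the equivalence}
The next lemma holds both in $\Whit(\hg)$ and in $\Oc(\W)$. We state it in the notation of the latter.

\begin{lemma}\label{Ext lem}
Let $E$ be projective, and set $Y=\MM(E)\langle p\rangle$.
\begin{enumerate}
\item If $Y'$ lives in degrees greater than $p$, then $\Hom(Y,Y')=\Ext^1(Y,Y')=0$.
\item If $Y'=\MM^\vee(E')\langle p'\rangle$, then $\Ext^1(Y,Y')=0$. Moreover, $\Hom(Y,Y')$ is $\Hom(E,E')$ for $p=p'$ and zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
The assertions on $\Hom$ follow from the two adjunctions. Consider an extension $0\to Y'\to Z\to Y\to0$. If $Z$ lives in degrees at least $p$, then a section $E\to Z_p$ extends to a section $Y\to Z$. In the remaining case of (2), we have $p'<p$ and $Z_{p'}=E'$. The adjunction then gives a retraction $Z\to Y'$.
\end{proof}

\begin{theorem}\label{equiv thm}
The functor $H\colon\Whit(\hg)\to\Oc(\W)$ is an equivalence.
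\end{theorem}
\begin{proof}
The functor is exact by Theorem \ref{exact thm}, and it commutes with direct sums.

First, we construct projective generators. For $p\geq0$, place $Q$ in degree $p$ and induce it to $\m\oplus\hu_+$. Divide by the part of negative degree, and induce the quotient to $\hg$ at level $k$. The resulting module $P_p$ represents the exact functor $M\mapsto\Wh(M_p)$. Hence the $P_p$ are projective and generate $\Whit(\hg)$. Each $P_p$ has a finite filtration with factors $M(V\otimes Q)\langle p'\rangle$, where $p'\leq p$ and $\dim V<\infty$. The modules $V\otimes Q$ are projective in $\Whit(\m)$. So $H(P_p)$ has a filtration with factors $\MM(E)\langle p'\rangle$, where $E$ is projective.

Next, we prove full faithfulness. Fix $P=P_p$, and call $M$ \emph{good} if
\[
\Hom(P,M)\xrightarrow{\sim}\Hom(HP,HM)\quad\text{and}\quad\Ext^1(HP,HM)=0.
\]
By Lemma \ref{Ext lem}, Theorem \ref{ind thm} and Skryabin's equivalence, all $M^\vee(N)\langle p'\rangle$ are good, and so are all modules living in degrees greater than $p$. Extensions of good modules are good. The kernel of a surjection between good modules is good, because $P$ is projective.

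Now let $M$ have lowest degree $p'$. The kernel and the cokernel of $M\to M^\vee(M_{p'})\langle p'\rangle$ live in degrees greater than $p'$. They are good by descending induction on $p'$. Hence the image is good, and so is $M$. Since every object has a presentation by direct sums of the $P_p$, the functor $H$ is fully faithful.

It remains to show that the essential image $\mathcal I$ is all of $\Oc(\W)$. It is closed under colimits by the above.

We claim that $\mathcal I$ is closed under extensions. Given $0\to HM'\to Z\to HM\to0$, choose a surjection $P\to M$ from a sum of the $P_p$, with kernel $M''$. Since $\Ext^1(HP,HM')=0$, the map $HP\to HM$ lifts to $Z$. Then $Z$ is the cokernel of a map $HM''\to HP\oplus HM'$, and the claim follows.

We claim that $\mathcal I$ is closed under submodules, and hence under quotients. Let $Z\subset HM$. Dividing $M$ by the largest submodule $M'$ with $HM'\subset Z$, we may assume that $M'=0$. If $Z\neq0$, its lowest component gives a nonzero map $\MM(E)\langle p\rangle\to Z$. By fullness, this map comes from a nonzero map to $M$. The reduction of its image lies in $Z$, a contradiction.

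Finally, any $Z\in\Oc(\W)$ is the union of the submodules generated by $Z_{\leq p}$, $p\in\Lambda$. The successive factors are quotients of modules $\MM(E)\langle p\rangle$. Therefore $Z\in\mathcal I$. This completes the proof.
\end{proof}

\section{Goldie ranks of invariant matrices}\label{rank sec}

\subsection{Generic conjugates}
Let $N$ be a simple $\m$-module, $I=\Ann N$ and $A=U(\m)/I$. The ring $A$ is prime and Noetherian. By Goldie's theorem \cite[Chapter 2]{MR}, its regular elements form a two-sided Ore set, and the localization $\mathcal Q$ is simple Artinian. Let $\gamma$ be the length of $\mathcal Q$ over itself. For a matrix $S$ over $U(\m)$ with $v$ columns, set
\[
\rk_I(S)=\gamma^{-1}\operatorname{length}(S\mathcal Q^v).
\]
This number depends only on $S$ and $I$.

Let $G$ be the simply connected group with Lie algebra $[\m,\m]$, and let $\K=\C(G)$. We make $\widetilde N=\K\otimes N$ an $A$-module by
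\[
(a\cdot t)(g)=(ga)\,t(g),\qquad a\in A,\quad t\in\widetilde N,
\]
where $ga$ denotes the adjoint action. This action is $\K$-linear.

\begin{lemma}\label{torsion lem}
Every regular element of $A$ acts injectively on $\widetilde N$.
\end{lemma}
\begin{proof}
By the Ore condition, the vectors killed by some regular element form a submodule $T$. It is also a $\K$-subspace. For $y\in[\m,\m]$, let $\partial_y$ be the corresponding left invariant vector field. Then $\partial_y(a\cdot t)=[y,a]\cdot t+a\cdot\partial_yt$. So the map $t\mapsto\partial_yt-y\cdot t$ is $A$-linear and preserves $T$. Hence $\partial_yT\subset T$.

Suppose that $T\neq0$. Choose a nonzero $t=\sum_{i=1}^l\phi_i\otimes n_i\in T$ with $l$ minimal and $\phi_1=1$. Minimality gives $\partial_yt=0$ for all $y$, so $t=1\otimes n$ with $n\neq0$. Thus there is $a\neq0$ such that $(ga)n=0$ for all $g$. The left ideal generated by the $ga$ is stable under $\ad\m$, hence two-sided. It kills $An=N$, which contradicts the faithfulness of $N$.
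\end{proof}

\subsection{Asymptotic ranks}
Let $V,V'$ be finite-dimensional semisimple $\m$-modules. An \emph{invariant matrix} is an element $S\in(\Hom(V,V')\otimes U(\m))^\m$. It defines an $\m$-homomorphism $S_N\colon V\otimes N\to V'\otimes N$.

\begin{prop}\label{rank prop}
Let $N_0\subset N_1\subset\cdots$ be nonzero finite-dimensional subspaces of $N$. Suppose that $\m N_j\subset N_{j+c}$ for a constant $c$, and that $\dim N_{j+1}/\dim N_j\to1$. Then, for every invariant matrix $S$,
\[
\lim_{j\to\infty}\frac{\dim\bigl(\Ker S_N\cap(V\otimes N_j)\bigr)}{\dim N_j}=\dim V-\rk_I(S).
\]
\end{prop}
\begin{proof}
Set $v=\dim V$ and $\widetilde N_j=\K\otimes N_j$. Let $r_j$ be the dimension over $\K$ of $S\cdot\widetilde N_j^{\,v}$. By invariance, applying $g$ to the entries of $S$ gives $\pi'(g)^{-1}S\pi(g)$, where $\pi,\pi'$ are the representations of $G$ on $V,V'$. These are invertible matrices over $\K$. Therefore $r_j=\dim_\C S_N(V\otimes N_j)$.

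Let $T$ be the block diagonal matrix with $\gamma$ copies of $S$, and set $l=\gamma\rk_I(S)$. Over $\mathcal Q$, the image and the kernel of $T$ are free direct summands, of ranks $l$ and $\gamma v-l$. Clearing denominators, we find matrices $B_1,\dots,B_4$ over $A$ and regular elements $a,a'$ such that
\[
B_1TB_2=a\,1_l,\qquad TB_4=0,\qquad B_3B_4=a'\,1_{\gamma v-l}.
\]
The conjugates of an element of $A$ span a finite-dimensional space. So there is $c'$ such that all entries of $B_2$ and $B_4$ map $\widetilde N_{j-c'}$ into $\widetilde N_j$. By Lemma \ref{torsion lem}, the matrices $TB_2$ and $B_4$ act injectively. Hence
\[
l\dim N_{j-c'}\leq\gamma r_j\leq\gamma v\dim N_j-(\gamma v-l)\dim N_{j-c'}.
\]
It follows that $r_j/\dim N_j\to l/\gamma=\rk_I(S)$.
\end{proof}

Fix a Cartan subalgebra of $\m$ containing $x$, and a Borel subalgebra of $\m$ that contains it and lies in $\m_{\leq0}$. Highest weights for $\m$ refer to this choice. Let $\xi$ be the half sum of the positive coroots. For $X$ in the category $\Oc$ of $\m$ and $s>0$, set $\Theta_X(s)=\tr_X\e^{s\xi}$.

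\begin{cor}\label{rank cor}
Let $N$ be a simple $\m$-module with annihilator $I$, and let $S$ be an invariant matrix.
\begin{enumerate}
\item If $N$ is a highest weight module, then $\lim_{s\to+0}\Theta_{\Img S_N}(s)/\Theta_N(s)=\rk_I(S)$.
\item If $N\in\Whit(\m)$ and $\dim\Wh(N)<\infty$, then
\[
\dim\Wh(\Img S_N)=\rk_I(S)\dim\Wh(N).
\]
\end{enumerate}
\end{cor}
\begin{proof}
Set $X=\Ker S_N$.

(1) Let $\mu$ be the highest weight. Let $N_j$ be the sum of the eigenspaces of $\mu(\xi)-\xi$ with eigenvalues at most $j$, and define $X_j$ in the same way. By the Hilbert--Serre theorem, $\dim N_j\sim bj^\delta$ with $b>0$, where $\delta$ is the Gelfand--Kirillov dimension of $N$. For some $c$,
\begin{equation}\label{sandwich eq}
X_{j-c}\subset X\cap(V\otimes N_j)\subset X_{j+c}.
\end{equation}
By Proposition \ref{rank prop}, $\dim X_j/\dim N_j\to\dim V-\rk_I(S)$. By Abel summation, $\Theta_X/\Theta_N$ has the same limit. Since $\Theta_{V\otimes N}/\Theta_N\to\dim V$, the assertion follows.

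(2) The algebra $U(\n)$ is positively graded by $\ad x$. For $Y\in\Whit(\m)$, set
\[
Y_j=\Hom_\n\bigl(U(\n)/U(\n)_{>j},\,Y\otimes\C_\chi\bigr)\subset Y.
\]
This filtration is functorial and compatible with submodules. By \eqref{vanish eq},
\[
\dim Y_j=\dim U(\n)_{\leq j}\cdot\dim\Wh(Y),
\]
and the first factor is asymptotic to a positive multiple of $j^{\dim\n}$.

If $U(\n)_{>c}$ kills a finite-dimensional module $V_1$, then $V_1\otimes Y_j\subset(V_1\otimes Y)_{j+c}$. Applying this to the action map $\m\otimes N\to N$, we get $\m N_j\subset N_{j+c}$ for large $c$. Applying it to $V\otimes N$ and to the contraction $V^*\otimes(V\otimes N)\to N$, we get \eqref{sandwich eq}. Hence $\dim\Wh(X)/\dim\Wh(N)=\dim V-\rk_I(S)$ by Proposition \ref{rank prop}. The assertion follows, since $\Wh$ is exact and $\dim\Wh(V\otimes N)=\dim V\dim\Wh(N)$.
\end{proof}

\section{Characters}\label{char sec}

\subsection{The character formula}
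The chosen Borel subalgebra of $\m$, together with $K$, $D$ and $\hu_+$, spans a Borel subalgebra of $\hg$. For a weight $\nu$ of level $k$, let $M(\nu)$ and $L(\nu)$ be the Verma and simple $\hg$-modules, and set $p(\nu)=-\nu(D)$. Let $\bar M(\nu)$ and $\bar L(\nu)$ be the corresponding $\m$-modules. If $p(\nu)=0$, then $M(\nu)=M(\bar M(\nu))$ and $L(\nu)=L(\bar L(\nu))$.

Define $c_{\mu,\nu}$ by \eqref{c eq}. For fixed $\mu$ and $p(\nu)$, only finitely many of them are nonzero, because each $L(\mu)_p$ has finite length over $\m$. For $k\neq-h^\vee$ they are given by \cite[Theorem 1.1]{KT}. Namely, write $\mu=w\circ\lambda$, where $w$ lies in the integral Weyl group and $\lambda$ is dominant (resp. antidominant) for the dot action. Take $w$ longest (resp. shortest) in its coset modulo the stabilizer of $\lambda$. Then $\ch L(\mu)$ equals
\[
\sum_{y\geq w}(-1)^{l(y)-l(w)}Q_{w,y}(1)\ch M(y\circ\lambda),\quad\text{resp.}\quad
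\sum_{y\leq w}(-1)^{l(w)-l(y)}P_{y,w}(1)\ch M(y\circ\lambda),
\]
where $P$ and $Q$ are the Kazhdan--Lusztig polynomials of the integral Weyl group and their inverses.

Let $E$ be a finite-dimensional simple $U(\m,f)$-module. Let $N_E\in\Whit(\m)$ be the simple module with $\Wh(N_E)=E$, and set $I_E=\Ann N_E$. The associated variety of $I_E$ is the closure of the orbit of $f$ in $\m$ \cite{P}, and every primitive ideal with this variety is of the form $I_E$ \cite{L1}. By \cite{Du}, there is a weight $\mu$ with $\Ann\bar L(\mu)=I_E$. We extend it to $\hg$ with level $k$ and $p(\mu)=0$.

\begin{theorem}\label{char thm}
For every such $\mu$ and every $k\in\C$, the character of $\LL(E)$ is given by \eqref{main eq}. The denominator in \eqref{main eq} is nonzero.
\end{theorem}
\begin{proof}
Fix $(p,\zeta)$, and set $V=U(\hu_-)_{-p,\zeta}$ and $V'=U(\hu_+)_{p,-\zeta}^*$. Multiply an element of $U(\hu_+)_{p,-\zeta}$ by an element of $V$, and project the product to $U(\m)$ modulo $\hu_-U(\hg)+U(\hg)\hu_+$ and $K-k$. This defines an invariant matrix $S=S_{p,\zeta}$. For every $\m$-module $N$, the component of $M(N)\to M^\vee(N)$ of bidegree $(p,\zeta)$ is $S_N$ under \eqref{pieces eq}. Hence $L(N)_{p,\zeta}=\Img S_N$.

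The modules $N_E$ and $\bar L(\mu)$ have the same annihilator. So Corollary \ref{rank cor} gives
\begin{equation}\label{compare eq}
\frac{\dim\bar H(L(N_E)_{p,\zeta})}{\dim E}=\rk_{I_E}(S_{p,\zeta})
=\lim_{s\to+0}\frac{\Theta_{L(\mu)_{p,\zeta}}(s)}{\Theta_{\bar L(\mu)}(s)}.
\end{equation}
Let $\Sigma(s)$ be the character of $S(\hu_-)$ with $\e^{s\xi}$ inserted. It is an invertible series whose coefficients are entire in $s$, and $\Sigma(0)=\ch S(\hu_-)$. By \eqref{c eq},
\[
\sum_{p,\zeta}\frac{\Theta_{L(\mu)_{p,\zeta}}(s)}{\Theta_{\bar L(\mu)}(s)}\,\e^\zeta q^p=\Sigma(s)\,\Psi(s),\qquad
\Psi(s)=\frac{\sum_\nu c_{\mu,\nu}\,\e^{s\nu(\xi)}\e^{(\nu-\mu)|_\z}q^{p(\nu)}}{\sum_{p(\nu)=0}c_{\mu,\nu}\,\e^{s\nu(\xi)}},
\]
since the Weyl denominator of $\m$ cancels. By \eqref{compare eq}, each coefficient of $\Psi(s)$ has a finite limit at $s=0$. We have $\LL(E)=H(L(N_E))$ by Theorem \ref{exact thm}. Therefore Corollary \ref{Euler cor} gives
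\[
\ch\LL(E)=\dim E\cdot\ch S(\hu_-^f)\cdot\lim_{s\to+0}\Psi(s).
\]

The function $\Theta_{\bar L(\mu)}$ has a pole at $s=0$ whose order is the Gelfand--Kirillov dimension of $\bar L(\mu)$. By \cite{J1}, this is half the dimension of the associated variety of $I_E$, namely $\frac12(\dim\m-\dim\m^f)$. The Weyl denominator vanishes to order $\frac12(\dim\m-\operatorname{rank}\m)$. So the denominator of $\Psi$ vanishes to order exactly $m$. The limit is then the quotient of the $m$-th derivatives at $s=0$, which is \eqref{main eq}. This completes the proof.
\end{proof}

In particular, $\ch\LL(E)/\dim E$ depends only on the primitive ideal $I_E$.

\subsection{Kazhdan--Lusztig multiplicities}\label{KL sec}
Suppose that $\m_{\frac12}=0$, so that $\n=\m_{>0}$. Let $\Oc^{\mathrm{par}}$ be the parabolic category $\Oc$ of $\m$ for $\m_{\leq0}$. By Kostant and Lynch \cite{Ko,Ly} (see also \cite{A3}), $H_i(\n,X\otimes\C_\chi)=0$ for $i>0$ and $X\in\Oc^{\mathrm{par}}$. Thus $\Oc^{\mathrm{par}}$ is acyclic with $i_0=\dim\n$. From now on, $\bar H$ and $H$ refer to this category.

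Generalized Verma modules are free over $U(\n)$, and their classes span the Grothendieck group of $\Oc^{\mathrm{par}}$. Hence there is a constant $b\neq0$ such that
\begin{equation}\label{dim eq}
\dim\bar H(X)=b\lim_{s\to+0}s^{\dim\n}\,\Theta_X(s),\qquad X\in\Oc^{\mathrm{par}}.
\end{equation}

Now let $f$ be principal in $\m$. Then $\Oc^{\mathrm{par}}$ is the whole category $\Oc$, and $U(\m,f)$ is the center of $U(\m)$ \cite{Ko}. The module $E_\lambda=\bar H(\bar M(\lambda))$ is the one-dimensional module given by the central character of $\bar M(\lambda)$. For $0\leq p(\lambda)\in\Lambda$, set
\[
\MM(\lambda)=\MM(E_\lambda)\langle p(\lambda)\rangle,\qquad\LL(\lambda)=\LL(E_\lambda)\langle p(\lambda)\rangle.
\]
We call $\lambda$ \emph{$\m$-antidominant} if $\bar M(\lambda)$ is simple. Multiplicities are defined by local composition series, and $\widehat\rho$ denotes a Weyl vector of $\hg$.

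\begin{theorem}\label{KL thm}
Suppose that $f$ is principal in $\m$, and let $k\in\C$.
\begin{enumerate}
\item $H(M(\lambda))\simeq\MM(\lambda)$. The module $H(L(\lambda))$ is $\LL(\lambda)$ if $\lambda$ is $\m$-antidominant, and zero otherwise.
\item $[\MM(\lambda):\LL(\mu)]=[M(\lambda):L(\mu)]$ for every $\m$-antidominant $\mu$ such that $\lambda-\mu$ lies in the root lattice of $\hg$. Every composition factor of $\MM(\lambda)$ has a unique such label $\mu$.
\item $\MM(\lambda)$ is simple if and only if $k\neq-h^\vee$ and $\langle\lambda+\widehat\rho,\beta^\vee\rangle\notin\Z_{>0}$ for all real roots $\beta$ of $\hu_+$.
\end{enumerate}
\end{theorem}

In Theorem C, the label $\mu$ is understood to be chosen as in (2).

\begin{proof}
(1) The socle of $\bar M(\lambda)$ is a Verma module, so $\bar H$ is one-dimensional on it. By exactness, $\bar H(\bar L(\lambda))=0$ unless $\bar M(\lambda)$ is simple. Now apply Theorems \ref{ind thm} and \ref{exact thm}.

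(2) Apply the exact functor $H$ to a local composition series of $M(\lambda)$. It remains to prove the uniqueness of the label. Suppose that $\LL(\mu)\simeq\LL(\mu')$ for two weights as in (2). Then they are conjugate under the dot action of the Weyl group of $\m$. Their difference lies in the root lattice of $\hg$ and in the span of the roots of $\m$, hence in the root lattice of $\m$. So they are conjugate under the integral Weyl group of $\m$. An orbit of this group contains only one antidominant weight.

(3) Both conditions are invariant under the dot action of the Weyl group of $\m$. So we may assume that $\lambda$ is $\m$-antidominant. If the numerical condition holds, then $M(\lambda)$ is simple by \cite{KK}, and so is $\MM(\lambda)$ by (1). Otherwise $M(\lambda)$ contains some $M(\nu)$ with $p(\nu)>p(\lambda)$, again by \cite{KK}. Then $\MM(\nu)$ is a nonzero proper submodule of $\MM(\lambda)$.
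\end{proof}

\subsection{Simple $\W$-algebras}\label{vacuum sec}
Let $\sigma=\e^{2\pi i\ad x}$, so that our modules are untwisted. Then $\m_{\frac12}=0$, and the Cartan subalgebra $\h$ of $\m$ is one of $\g$. We take the $e_\alpha$ to be root vectors, indexed by the set $\Delta_{>0}$ of roots of $\g_{>0}$. For $\alpha\in\Delta_{>0}$, let $n_\alpha$ be the least $n\in\alpha(x)+\Z$ with $n+\alpha(\vartheta)>0$. Set
\[
\lambda_0=(k+h^\vee)(x|\cdot)-\sum_{\alpha\in\Delta_{>0}}n_\alpha\alpha\in\h^*.
\]
By Lemma \ref{PBW lem}, the algebra $\Zhu(C_+^0)$ is generated by the $J^u_{[0]}$ with $u\in\m_{\leq0}$. The map $\Zhu(\W)\to\bar C$ factors through it by (W3).

\begin{lemma}\label{top lem}
Let $X$ be the $\m$-module induced from a character $\lambda$ of $\m_{\leq0}$. Then $\Zhu(\W)$ acts on the line $\bar H(X)$ through the character of $\Zhu(C_+^0)$ that sends $J^h_{[0]}$ to $(\lambda+\lambda_0)(h)$ for $h\in\h$, and $J^u_{[0]}$ to zero for root vectors $u$.
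\end{lemma}
\begin{proof}
The line is spanned by the class of $v\otimes\omega$, where $v$ generates $X$ and $\omega$ spans $\bigwedge^{\dim\n}\n^*$. The $J^u_{[0]}$ preserve $\C\,v\otimes\omega$. For root vectors $u$, they kill it by weight considerations.

The vector $\omega$ is killed by $(\varphi_\alpha)_{(n)}$ for $n\geq n_\alpha-\alpha(x)$, and by $(\varphi^\alpha)_{(n)}$ for $n\geq\alpha(x)-n_\alpha$. So the zero mode of $:\!\varphi_\alpha\varphi^\alpha\!:$ acts on it by $\alpha(x)-n_\alpha$. The assertion follows from \eqref{shift eq} and the identity $\sum_{\alpha\in\Delta_{>0}}\alpha(x)\alpha(h)=h^\vee(x|h)$.
\end{proof}

Now take $\vartheta=0$. Then $\m=\bigoplus_{j\in\Z}\g_j$, and $n_\alpha$ is $1$ if $\alpha(x)\in\Z$ and $\frac12$ otherwise. In particular, $\lambda_0$ is a character of $\m_{\leq0}$. Set
\[
X_k=U(\m)\otimes_{U(\m_{\leq0})}\C_{-\lambda_0}.
\]

\begin{theorem}\label{vacuum thm}
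The module $X_k$ has exactly one composition factor $\bar L(\mu)$ of Gelfand--Kirillov dimension $\dim\n$. For this $\mu$, we have $\W_k(\g,f)\simeq H(L(\mu))$ as $\W$-modules, and $\ch\W_k(\g,f)$ is given by \eqref{main eq} with $\dim E=1$.
\end{theorem}
\begin{proof}
The vacuum of $C_+^0$ is killed by all $J^u_{[0]}$. By Lemma \ref{top lem}, $E=\bar H(X_k)$ is therefore the top space of $\W$. So $\W_k(\g,f)=\LL(E)$.

Since $\bar H$ is exact and $\dim E=1$, exactly one composition factor $\bar L(\mu)$ of $X_k$ has a nonzero reduction, and that reduction is $E$. By \eqref{dim eq}, it is the only factor of Gelfand--Kirillov dimension $\dim\n$. Theorem \ref{exact thm} gives $H(L(\mu))\simeq\LL(E)$.

By \eqref{dim eq} again, $\dim\bar H(L(\mu)_{p,\zeta})$ equals the limit on the right of \eqref{compare eq}. Moreover, $\dim\n=\frac12(\dim\m-\dim\m^f)$. So the computation following \eqref{compare eq} applies to $H(L(\mu))$ and gives \eqref{main eq}.
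\end{proof}

\section{Examples}\label{ex sec}

\subsection{Wakimoto representations}
Let $f$ be principal in a Levi subalgebra containing $e,x,f$. Take $\sigma=\e^{2\pi i\ad x}$, and take $\vartheta$ generic in the center of this Levi subalgebra, which is then equal to $\m$. No root of $\g_0$ vanishes on $\vartheta$. Let $\Delta_0^+$ be the set of those that are positive on it.

For $\eta\in\h^*$, let $W_\chi(\eta)=\mathcal A_{\Delta_0^+}\otimes\mathcal H_\eta\otimes\Phi(\g_{\frac12})$ be the Wakimoto representation of \cite[Section 4]{G}. The action of $\W$ factors through the Miura map, and $J^h_{[0]}$ acts on the top line by $\eta(h)$.

\begin{cor}\label{Wak cor}
Let $k\neq-h^\vee$ and $p(\lambda)=0$. Then $W_\chi(\lambda|_\h+\lambda_0)$ has the same composition multiplicities as $\MM(\lambda)$. They are thus given by Theorem \ref{KL thm}~(2).
\end{cor}
\begin{proof}
The two modules have the same top space by Lemma \ref{top lem}. They have the same character, because $\g^f\simeq\g_0\oplus\g_{\frac12}$ as modules over $\sigma$ and $\z$.

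Replace $\lambda$ by $\lambda+s\eta$, with $\eta\in\h^*$ regular. The canonical map from the Verma module to the Wakimoto module is, in each degree, a map of free $\C[s]$-modules of the same finite rank. By Theorem \ref{KL thm}~(3), it is bijective for all but countably many values of $s$. After localization at $s=0$, it is therefore injective, and its cokernel $Z$ is finite-dimensional in each degree. The kernel and the cokernel of the specialization at $s=0$ are the kernel and the cokernel of $s$ on $Z$. These have the same multiplicities.
\end{proof}

\subsection{Subregular nilpotent}\label{subregular sec}
Let $f$ be subregular, $\sigma=1$ and $\vartheta=0$. Then $\m=\g$ and $m=1$. Let $\alpha$ be a simple root, and suppose that $2(k+h^\vee)/(\alpha|\alpha)=u/v$ with coprime positive integers $u,v$. Let $a$ be an integer with $0<a<u$. Let $\mu$ be a very general weight with $\langle\mu+\widehat\rho,\alpha^\vee\rangle=a$.

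The module $\bar L(\mu)=\bar M(\mu)/\bar M(\mu-a\alpha)$ has Gelfand--Kirillov dimension one less than that of a Verma module. So its annihilator is $I_E$ for some finite-dimensional simple $E$. The integral Weyl group is generated by the reflections in $\alpha$ and $-\alpha+v\delta$, and $\mu$ is regular dominant for it. The weights $\nu$ with $c_{\mu,\nu}\neq0$ are indexed by $n\in\Z$ and a sign, with
\[
\langle\nu+\widehat\rho,\alpha^\vee\rangle=\pm(a+2nu),\qquad c_{\mu,\nu}=\pm1,\qquad p(\nu)=vn(a+nu).
\]
Theorem \ref{char thm} gives
\[
\ch\LL(E)=\frac{\dim E}{a}\cdot\frac{\sum_{n\in\Z}(a+2nu)\,q^{vn(a+nu)}}{\prod_{n\geq1}(1-q^n)^{\operatorname{rank}\g+2}}.
\]

For $\g$ of type $G_2$, the Dynkin grading is the only good grading for $f$, and $\g_0$ has one pair of roots. If $\alpha$ has the other length, then no nonzero module in $\Oc^{\mathrm{par}}$ has the central character of $E$. These simple $\W$-modules therefore lie outside the range of the reduction functor of \cite{A3}.

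\end{document}
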